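\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,mathrsfs,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Roman{main}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathbb W}
\newcommand{\EE}{\mathcal E}
\newcommand{\MM}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\U}{\mathcal U}
\newcommand{\KK}{\mathcal K}
\newcommand{\D}{\mathscr D}
\newcommand{\TT}{\mathscr T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Ps}{\Pi^{\sin}}
\DeclareMathOperator{\diff}{diff}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

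\title[Lubrication limit of fluctuating Stokes flow]{The stochastic thin-film equation as the lubrication limit of fluctuating Stokes flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60J46, 60H17, 76A20, 76D08}
\keywords{Fluctuating hydrodynamics, free boundary, lubrication approximation, thin-film equation, Dirichlet forms, Mosco convergence}

\begin{document}

\begin{abstract}
Gr\"un, Mecke and Rauscher obtained the stochastic thin-film equation from the Landau--Lifshitz equations of fluctuating hydrodynamics by a formal long-wave expansion. We prove this limit, with white thermal noise, for a planar film without inertia.

We first construct the free-boundary Stokes flow with thermal stress as a reversible diffusion, for a surface with capillary and bending energy. We then fix the temperature and the material constants and let the length $L$ of the film tend to infinity, its thickness being of order $L^{1/2}$. On the time scale $L^{5/2}$, the height converges in law to the stochastic thin-film diffusion of Gess, Otto and Sauerbrey with the degenerate mobility $h^3/3$. A slip length comparable to the thickness gives $h^3/3+bh^2$. The convergence holds on every time interval, in the optimal H\"older spaces, and requires no lower bound on the height. The surface tension is renormalized in an explicit way, while the mobility is not.

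The slope of the surface does not become small in this limit, so the classical expansion is not available. The proof rests on transformations which carry the thermal roughness along the film and leave the Gibbs measure quasi-invariant.
\end{abstract}

\maketitle

\section{Motivation}

\subsection{A liquid film in fluctuating hydrodynamics}
Consider a planar film $\{0<\bar z<\bar h(\bar x)\}$ in a container $0<\bar x<L$, with surface energy
\begin{equation}\label{e:energy}
E(\bar h)=\int_0^L V(\bar h')+\tfrac12(\bar h'')^2,\qquad V(s)=\gamma\sqrt{1+s^2}.
\end{equation}
The first term is the surface tension $\gamma>0$ times the arc length. The second is a linearized bending energy, which gives the Gibbs measure a meaning on small scales. We choose units in which the viscosity, the bending rigidity and $k_BT$ equal one. Without inertia, the Landau--Lifshitz equations for the velocity $w$ and the stress $\Sigma=\nabla w+\nabla w^\top-P\,\mathrm{id}+\xi+\xi^\top$ read
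\begin{equation}\label{e:LL}
\begin{cases}
\nabla\cdot\Sigma=0,\quad \nabla\cdot w=0,&\text{in the liquid},\\
\Sigma n=-\frac{\delta E}{\delta\bar h}\,n,\quad \partial_t\bar h=w_2-w_1\bar h',&\text{on the free surface}.
\end{cases}
\end{equation}
Here $\xi$ is a matrix of independent space-time white noises. The container is impermeable. Its side walls are frictionless and meet the surface at a right angle. On the substrate we impose either no slip, or Navier slip together with the corresponding thermal force.

Gr\"un, Mecke and Rauscher \cite{GMR} argued that long and flat films in fluctuating hydrodynamics obey
\begin{equation}\label{e:STFE}
\partial_th+\partial_x\bigl(m(h)\partial_x^3h\bigr)=\partial_x\bigl(\sqrt{2m(h)}\,\xi\bigr),\qquad m(h)=\tfrac13h^3+bh^2,
\end{equation}
where $\xi$ is now a scalar white noise and $b\ge0$ is the rescaled slip length; see also \cite{DMS}. This equation is singular and degenerate. Gess, Otto and Sauerbrey \cite{GOS} recently gave it a meaning through Dirichlet forms. It thereby becomes a mathematical question whether \eqref{e:STFE} follows from \eqref{e:LL}.

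\subsection{The free-boundary problem as a Langevin equation}\label{ss:langevin}
The following formal computation tells us how to define solutions of \eqref{e:LL}. Let $D$ be the viscous dissipation, a quadratic form on incompressible fields $\tilde w$, and let $\dot h(\tilde w)$ be the surface velocity induced by $\tilde w$. Testing \eqref{e:LL} gives
\[
D(w,\tilde w)=-\diff E.\dot h(\tilde w)+\sqrt2\,\zeta(\tilde w),
\]
where $\zeta$ is white in time and has covariance $D$. For a function $p$, let $w_p$ represent the functional $\tilde w\mapsto\int p\,\dot h(\tilde w)$ with respect to $D$, and put $g^{\bar h}(p,q)=D(w_p,w_q)$. The choice $\tilde w=w_p$ yields
\[
\frac{\mathrm d}{\mathrm dt}\int p\,\bar h=-g^{\bar h}(p,\diff E)+\sqrt2\,\zeta(w_p),
\]
with a noise term of intensity $2g^{\bar h}(p,p)$. Hence \eqref{e:LL} is the overdamped Langevin equation for the metric $g$ and the energy $E$. The interpretation of its multiplicative noise is fixed by detailed balance with respect to $e^{-E}\mathrm d\bar h$. As is done in \cite{GOS} for \eqref{e:STFE}, we therefore take the corresponding Dirichlet form as the definition of the dynamics.

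\subsection{Rescaling and definition of the pre-Dirichlet forms}
Let $\mathsf A=-\frac12\partial_s^2+V-\lambda_0$ on $L^2(\R)$, where $\lambda_0$ is chosen so that the lowest eigenvalue is zero. The spectrum is discrete, and the normalized ground state $\varphi_0>0$ is even. We set
\begin{equation}\label{e:scaling}
\sigma^2=2\langle s\varphi_0,\mathsf A^{-1}s\varphi_0\rangle,\qquad \eps=\frac{\sigma}{\sqrt L},\qquad h_t(x)=\frac1{\eps L}\,\bar h_{L^2t/\eps}(Lx),\quad x\in O=(0,1).
\end{equation}
We take $L\ge4$, the mean thickness $\eps L=\sigma\sqrt L$, and the slip length $b\eps L$. Thus $\eps$ is the aspect ratio, $\int_Oh=1$, and the physical slope is
\[
s=\eps h'.
\]

Let $\mu_L$ be the probability measure on $\Y=\{h\in C^1(\overline O):\int h=1,\ h'(0)=h'(1)=0\}$ under which $s$ has a density proportional to $\exp(-L\int_OV(s))$ with respect to the law of $\sqrt L\beta$, where $\beta$ is a standard Brownian bridge. This is the Gibbs measure of \eqref{e:energy} in the new variables. Let $\mu$ be the law of a Brownian motion, shifted to have spatial mean one. Conditioning on $\min h>0$ gives the measures $\mu_L^+$ and $\mu^+$.

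For positive $h\in\Y$ let $\Omega_h=\{(x,z):x\in O,\ 0<z<h(x)\}$. A field $(u,v)\in H^1(\Omega_h)^2$ is \emph{admissible} if $\partial_xu+\partial_zv=0$, $u=0$ on the side walls, $v=0$ on the substrate and, in case $b=0$, also $u=0$ on the substrate. Its rescaled dissipation and its surface velocity are
\[
D_L(u,v)=\int_{\Omega_h}(\partial_zu+\eps^2\partial_xv)^2+2\eps^2(\partial_xu)^2+2\eps^2(\partial_zv)^2+\frac1b\int_Ou(\cdot,0)^2,\qquad \dot h=-\partial_x\int_0^hu\dd z,
\]
where the boundary term is absent if $b=0$. By Korn's inequality, $D_L^{1/2}$ is equivalent to the $H^1$-norm on admissible fields. The surface velocities therefore form a Hilbert space $\mathcal T_h$, with norm and dual metric
\[
|\dot h|_{L,h}^2=\min\{D_L(u,v):(u,v)\text{ induces }\dot h\},\qquad g_L^h(p,p)=\sup_{D_L(u,v)\le1}\Bigl(\int_{\Omega_h}u\,p'\Bigr)^2.
\]

Let $\Pi_K$ be the $L^2$-projection onto the span of $\cos(\pi k\cdot)$, $0\le k\le K$. Let $\D_0$ consist of the functions $F(h)=\Phi(\Pi_Kh)$ with $K$ arbitrary and $\Phi\in C^1_b$. For such $F$ we define
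\begin{align}
\EE_L(F)&=\int\Gamma_L(F)\dd\mu_L^+,\qquad \Gamma_L(F)(h)=g_L^h(\diff F,\diff F),\label{e:EL}\\
\EE(F)&=\int\!\!\int_Om(h)\,(\partial_x\diff F)^2\dd x\dd\mu^+.\label{e:E}
\end{align}
By \cite[Theorem I]{GOS}, the form \eqref{e:E} is closable on $L^2(\mu^+)$ and its closure $(\EE,\D(\EE))$ has an associated diffusion. We call it the \emph{stochastic thin-film diffusion}. The core used in \cite{GOS} gives the same closure as $\D_0$, because cosine polynomials are dense in $H^1(O)$.

\section{Results and discussion}

\subsection{The fluctuating Stokes flow}
We write $C^{1/8-,1/2-}_{t,x}$ for the Fr\'echet space of functions which belong to $C^{\alpha/4,\alpha}([0,T]\times\overline O)$ for all $\alpha<1/2$ and $T<\infty$. Profiles are also regarded as elements of the compact space $\mathcal P$ of probability measures on $\overline O$.

\begin{main}[Existence]\label{thm:ex}
Let $\gamma>0$, $b\ge0$ and $L\ge4$. The form \eqref{e:EL} is closable on $L^2(\mu_L^+)$. Its closure is a regular, local and conservative Dirichlet form on $\mathcal P$. The associated diffusion $h^L$, started from $\mu_L^+$, has paths in $C^{1/8-,1/2-}_{t,x}$.
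\end{main}

No cutoff is applied to the noise, the velocity or the surface. For $b=0$, the processes $h^L$ are rescalings of a single physical model, in which only the size of the container and the amount of liquid vary.

\subsection{The lubrication limit}
The main result is the following. Mosco convergence is recalled in Appendix~\ref{app}.

\begin{main}[Derivation of the stochastic thin-film equation]\label{thm:lim}
Let $\gamma>0$, $b\ge0$ and $m(h)=\frac13h^3+bh^2$, and let $L\to\infty$ along any sequence.
\begin{enumerate}[(i)]
\item The measures $\mu_L^+$ converge weakly to $\mu^+$, and $\EE_L$ converges to $\EE$ in the sense of Mosco.
\item Let $\rho_L$ be probability densities with $\sup_L\int_{\{\rho_L>M\}}\rho_L\dd\mu_L^+\to0$ as $M\to\infty$, and suppose that $\rho_L\mu_L^+\to\rho\mu^+$ weakly on $C(\overline O)$. Then $h^L$, started from $\rho_L\mu_L^+$, converges in law on $C^{1/8-,1/2-}_{t,x}$ to the stochastic thin-film diffusion started from $\rho\mu^+$.
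\end{enumerate}
\end{main}

The processes are not stopped when the film becomes thin. Besides equilibrium, (ii) covers every convergent sequence of initial laws with bounded relative entropy. For example, one may condition $\mu^+_L$ on an arbitrarily small uniform ball around any continuous profile $h_*\ge0$ of mass one. In the original units, the limit equation has the bare viscosity and the surface tension $\sigma^{-2}$. The arc length and the bending energy enter only through this constant.

The theorem concerns the model of Section 1: the flow is planar, inertia is neglected, and the surface is a graph. As in \cite{GOS}, nothing is asserted about individual deterministic initial profiles.

\subsection{The role of thermal roughness}
Lubrication theory assumes small slopes, whereas under $\mu_L$ the slope $s$ is of order one and oscillates on the scale $1/L$. This turns out to be harmless for the upper bound on $\EE_L$. It is the main obstacle for the lower bound, as the following informal discussion explains.

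In \cite[Section 7]{GOS}, lower bounds are obtained by estimating the metric in smooth directions $\dot h$. Here, a flow with smooth $\dot h$ has to follow the oscillations of the surface. But a rough boundary with perfect slip acts like a no-slip wall \cite{Ri,CFS}. For $b=0$ one should therefore expect this approach to give only the mobility $h^3/12$ of a closed channel.

The flow responsible for $h^3/3$ has a horizontal velocity $U\neq0$ at the surface and carries the roughness along. This contributes a term $-Uh'$ to $\dot h$, which becomes as singular as white noise. We show that observables of bounded energy do not feel its high frequencies. To this end, we complete $Uh'$ to a vector field whose divergence with respect to $\mu_L$ is of order $\eps^{-1}$ (Proposition~\ref{p:div}). We then prove that such observables depend on the high frequencies only to order $o(\eps)$ (Lemma~\ref{l:poincare}).

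The result is a lower bound in terms of weak derivatives on $\{h>0\}$. It remains to identify the weak and the strong Sobolev space, a problem left open for degenerate mobilities in \cite[Subsection 2.2]{GOS}. We do this for the mobilities \eqref{e:STFE} in Section~\ref{s:HW}.

\subsection{Earlier work}
Derivations of \eqref{e:STFE} at the level of rigor of physics are given in \cite{DMS,GMR,DGKP} and, starting from particles, in \cite{KK}. Mathematical work on \eqref{e:STFE} with white noise takes the equation as given; it includes the discretization \cite{GGKO}, the model estimates \cite{GT} and the construction \cite{GOS}. Without noise, the lubrication limit was justified for Darcy flow in \cite{GO,KM}, for smooth positive Stokes films in \cite{GP}, and recently for Navier--Stokes films in \cite{NS}. For fluid-structure interaction with spatially regular noise, see for instance \cite{KC}. We are not aware of an earlier rigorous lubrication limit with thermal noise.

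From \cite{GOS} we take the Dirichlet form framework, the tightness argument, and the plan of enclosing the limit between a weak and a strong form. Closability through integration by parts goes back to \cite{AR}. Correcting test objects on small scales is the theme of Varadhan's non-gradient method \cite{Va}, and conditioning on coarse variables to exploit convexity is in the spirit of \cite{GOVW}. For flat metrics, stability of diffusions with log-concave invariant measures is due to \cite{ASZ,Za}. The change of variables for the Brownian bridge in Subsection~\ref{ss:div} is the classical Sturm--Liouville transformation, cf.\ \cite[Chapter XI]{RY}.

\subsection{Notation}
We write $\|\cdot\|_r$ for the norm of $L^r(O)$ and $\|\cdot\|=\|\cdot\|_2$. We put $\Pi_K^\perp=1-\Pi_K$ and denote the projection onto the first $K$ sine modes by $\Ps_K$. The space $\X=W^{1/4,8}(O)$ embeds into $C(\overline O)$ and carries the norm
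\[
\|h\|_\X^8=\int h^8+\iint\frac{|h(x)-h(y)|^8}{|x-y|^3}\dd x\dd y,
\]
which is smooth away from zero. We set
\[
\MM=\Bigl\{h\in\X:\int h=1\Bigr\},\qquad \U=\{h\in\MM:h>0\},\qquad \U_\delta=\{h\in\MM:\delta<h<1/\delta\},
\]
with the inequalities required on $\overline O$. Let $\TT$ be the set of $G\in C^1_b(\MM)$ which vanish outside some $\U_\delta$. Since the norm is smooth, every compact subset of $\U$ admits cutoff functions in $\TT$ which are supported in an arbitrarily small neighborhood of it. We fix a smooth $\theta\colon\R\to[0,1]$ with $\theta=1$ on $(-\infty,1]$ and $\theta=0$ on $[2,\infty)$. Implicit constants may depend on $\gamma$, $b$, exponents and fixed test functions, but not on $L$, $K$ or $h$. Standard results are listed as (A1)--(A6) in Appendix~\ref{app}.

\section{The Gibbs measures}

\subsection{Results of this section}
Here $\E$, $\Var$ and $\|\cdot\|_{L^q}$ refer to $\mu_L$.

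\begin{proposition}\label{p:static}
For all $q<\infty$, $x,y\in\overline O$, $K\ge1$ and uniformly in $f\in L^2(O)$,
\begin{gather}
\|s(x)\|_{L^q}\lesssim1,\qquad \|s(x)-s(y)\|_{L^q}\lesssim(L|x-y|)^{1/2},\qquad \E\|s\|_\infty^q\lesssim L,\label{e:slope}\\
\Bigl\|\int fh'\Bigr\|_{L^q}\lesssim\|f\|,\label{e:linear}\\
\|\Pi_K^\perp h(x)\|_{L^q}\lesssim K^{-1/2},\qquad \bigl\|\|\Pi_K^\perp h\|_\X\bigr\|_{L^q}\lesssim K^{-1/4},\qquad \bigl\|\|h\|_\X\bigr\|_{L^q}\lesssim1.\label{e:tail}
\end{gather}
If $f$ is bounded and $\varphi\in C^1(\R)$ has a polynomially bounded derivative, then
\begin{equation}\label{e:LLN}
\Var\int f\varphi(s)\lesssim L^{-1}.
\end{equation}
Moreover, $\mu_L\to\mu$ and $\mu_L^+\to\mu^+$ weakly on $\MM$, and $\mu_L(\U)\to\mu(\U)>0$. The bounds \eqref{e:tail} also hold for $\mu$.
\end{proposition}

For a vector field $X$ we write $\partial_XF=\diff F.X$. We say that $X$ has the divergence $\Div X\in L^2(\mu_L)$ if
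\[
\E\,\partial_XF=-\E[F\Div X]\qquad\text{for all }F\in C_b^1(\MM).
\]
For $U\in C^\infty(\overline O)$ with $U(0)=U(1)=0$ we introduce the \emph{transport field}
\begin{equation}\label{e:XU}
X_U(h)=Uh'-\frac32\int_0^{\cdot}U'h'+c=(Uh)'+Y_U(h),
\end{equation}
where $c=c(h)$ makes $X_U$ mean-free. The remainder $Y_U$ is mean-free as well. An integration by parts shows that
\begin{equation}\label{e:YU}
\|Y_U\|_\infty\lesssim\|h\|_\infty,\qquad \|Y_U'\|\lesssim\|h\|_\infty+\eps^{-1}\|s\|.
\end{equation}

\begin{proposition}\label{p:div}
Let $e$ be a mean-free cosine polynomial, let $U$ be as above, and let $1\le K\le L$. The fields $e$, $X_U$ and $\Pi_KX_U$ have divergences, and
\[
\|\Div e\|_{L^2}\lesssim1,\qquad \|\Div X_U\|_{L^2}\lesssim\eps^{-1},\qquad \|\Div\Pi_KX_U\|_{L^2}\lesssim K^{3/2}.
\]
\end{proposition}

\subsection{Convexity}
In the variables \eqref{e:scaling}, the Hessian of the energy is
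\begin{equation}\label{e:Q}
Q_h(Y)=\sigma^2\int V''(s)(Y')^2+\sigma^{-2}\eps^4\int(Y'')^2,\qquad V''(s)=\gamma(1+s^2)^{-3/2}.
\end{equation}

\begin{lemma}\label{l:BL}
Let $K\ge0$, and let $\mathcal C\subset\Y$ be nonempty, open and convex. Let $F\in C^1(\mathcal C)$ and $A\in C(\mathcal C)$ grow at most polynomially. Assume that $(\partial_YF)^2\le A\,Q_h(Y)$ on $\mathcal C$ for all cosine polynomials $Y$ with $\Pi_KY=0$. If $\bar F$ is the conditional expectation of $F$ given $\Pi_Kh$ under $\mu_L(\cdot\,|\,\mathcal C)$, then
\[
\int_{\mathcal C}(F-\bar F)^2\dd\mu_L\le\int_{\mathcal C}A\dd\mu_L.
\]
\end{lemma}

\begin{proof}
Under the Brownian reference measure, the cosine modes of $h$ are independent Gaussians. Fix $\Pi_Kh$ and replace $h$ by $\Pi_Nh$ in $F$, $A$, $\mathbf 1_{\mathcal C}$ and the density of $\mu_L$. By the Brascamp--Lieb inequality (A1) in the modes $K<k\le N$, the variance of $F$ is then at most the mean of $A$. As $N\to\infty$, we have $\Pi_Nh\to h$ in $C^1$, almost surely and in all moments. The boundary of an open convex set is a null set for a Gaussian measure of full support. We may therefore pass to the limit, and then integrate over $\Pi_Kh$.
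\end{proof}

\subsection{Static estimates and convergence}
\begin{proof}[Proof of Proposition \ref{p:static}]
\emph{Step 1. (Moments of the slope)} Let $k_t$ be the kernel of $e^{-t\mathsf A}$. By the Feynman--Kac formula, $s(x)$ has the density $k_{Lx}(0,y)k_{L(1-x)}(y,0)/k_L(0,0)$, and $k_1(y,y)\lesssim e^{-\gamma|y|}$. By the spectral theorem, $k_t(y,y)$ decreases to $\varphi_0(y)^2$ and $k_t(0,y)^2\le k_t(0,0)k_t(y,y)$. Hence $k_t(0,y)\lesssim e^{-\gamma|y|/2}$ for $t\ge1$, and $\int k_t(0,y)\dd y\lesssim1$ for all $t>0$. One of $Lx$ and $L(1-x)$ exceeds one, so the first bound in \eqref{e:slope} follows.

\emph{Step 2. (Variances)} We apply Lemma~\ref{l:BL} with $K=0$ and $\mathcal C=\Y$. The first term of \eqref{e:Q} gives
\[
\Var\int f\varphi(s)\le\frac1L\,\E\int\frac{f^2\varphi'(s)^2}{V''(s)}\lesssim\frac{\|f\|^2}L,
\]
and the second gives $\Var(s(x)-s(y))\le L|x-y|$. This proves \eqref{e:LLN}. Linear functionals of $s$ have symmetric log-concave laws, so (A1) yields \eqref{e:linear} and the second bound in \eqref{e:slope}. The third follows from Kolmogorov's criterion on intervals of length $1/L$ and summation.

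The variable $\Pi_K^\perp h(x)$ has the form $\int fh'$ with $\|f\|^2\lesssim1/K$. Its increment between $y$ and $x$ has this form with $f=(1-\Ps_K)\mathbf 1_{(y,x)}$, so that $\|f\|^2\lesssim\min\{|x-y|,1/K\}$. Now \eqref{e:tail} follows from \eqref{e:linear} and Minkowski's inequality. The same argument applies to $\mu$.

\emph{Step 3. (Convergence)} For $|\tau|<\gamma$, the operators $\mathsf A-\tau s$ form an analytic family with compact resolvent. By perturbation theory \cite[Chapter VII]{Ka}, as $\tau\to0$ the lowest eigenvalue is $-\frac12\sigma^2\tau^2+O(|\tau|^3)$, its eigenprojection converges in norm, and the spectral gap stays bounded below. Let $f$ take the values $f_i$ on consecutive intervals of lengths $l_i$, and put $\tau_i=f_i/(\sigma\sqrt L)$. With suitable $t_i=l_iL+O(1)$,
\[
\E\exp\int_{1/L}^{1-1/L}fh'=\frac{\bigl\langle k_1(0,\cdot),\prod_ie^{-t_i(\mathsf A-\tau_is)}\,k_1(0,\cdot)\bigr\rangle}{k_L(0,0)}\longrightarrow\exp\Bigl(\frac12\sum_il_if_i^2\Bigr),
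\]
because $\langle k_1(0,\cdot),\varphi_0\rangle=\varphi_0(0)$. By \eqref{e:linear} and approximation, $\int fh'$ converges in law to $N(0,\|f\|^2)$ for every $f\in L^2(O)$. So the law of $\Pi_Kh$ converges for each $K$, and \eqref{e:tail} gives $\mu_L\to\mu$. Finally, $\U$ is open and convex, whence $\mu(\U)>0$ and $\mu(\partial\U)=0$.
\end{proof}

\subsection{Integration by parts}\label{ss:div}
\begin{proof}[Proof of Proposition \ref{p:div}]
\emph{Step 1. (Finitely many modes)} Given $\Pi_K^\perp h$, the first $K$ modes have a smooth density $e^{-\Phi}$ with Gaussian decay and $D^2\Phi=Q_h$. An affine field $W$ in these modes has the divergence $\tr DW-\partial_W\Phi$. Integrating by parts twice gives
\[
\E(\Div W)^2=\E\bigl[\tr\bigl((DW)^2\bigr)+Q_h(W)\bigr].
\]
For $W=e$ this is bounded. With $e_k=\sqrt2\cos(\pi k\cdot)/(\pi k)$ we have
\[
\Pi_KX_U=\sum_{k=1}^Kw_ke_k,\qquad w_k=-\int h'\bigl(Ue_k''+\tfrac32U'e_k'\bigr).
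\]
Here $\sum_l(\partial_{e_l}w_k)^2\lesssim k^2$ by Bessel's inequality, and $\E w_k^2\lesssim k^2$ by \eqref{e:linear}. Since $K\le L$, we also have $Q_h(\Pi_KX_U)\lesssim\sum_kw_k^2$. Thus $\E(\Div\Pi_KX_U)^2\lesssim K^3$.

\emph{Step 2. (The transport field)} Let $\phi_t$ be the flow of $U$ on $\overline O$ and $\varrho_t=(\phi_t')^{-1/2}$. Define $R_th\in\Y$ by $(R_th)'=\varrho_t\,h'\circ\phi_t$. A change of variables gives
\[
R_th(x)=c_t+\int_0^{\phi_t(x)}(\phi_{-t}')^{3/2}h',\qquad \int V\bigl(\eps(R_th)'\bigr)=\int V\bigl((\phi_{-t}')^{1/2}s\bigr)\phi_{-t}'.
\]
If $h'\in C^{2/5}$, both expressions are continuously differentiable in $t$, the first one in $\X$. For $|t|\le1$ their derivatives grow at most linearly in $\|h'\|_{C^{2/5}}$. At $t=0$ the derivatives are $X_U(h)$ and $-\int U'(V(s)+\frac12sV'(s))$.

Put $q_t=\varrho_t''/\varrho_t=-\frac t2U'''+O(t^2)$. Since $\varrho_t^2\phi_t'=1$, the functions $\varrho_t\phi_t$ and $\varrho_t(1-\phi_t)$ solve $y''=q_ty$ and have Wronskian of modulus one. The covariance of $\varrho_t\,\beta\circ\phi_t$ is therefore the Dirichlet Green function of $-\partial_x^2+q_t$. For small $t$, its law consequently has a density proportional to $\exp(-\frac12\int q_t\beta^2)$ with respect to that of $\beta$. We apply this to the function $F\exp(-L\int V(s))$ and differentiate at $t=0$. The result is
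\[
\Div X_U=L\int U'\bigl(V(s)+\tfrac12sV'(s)\bigr)-\frac1{4L}\int U'''s^2+\text{const}.
\]
Taking $F=1$ shows that the mean of this expression vanishes. By \eqref{e:LLN}, its variance is $O(L)=O(\eps^{-2})$.
\end{proof}

\section{The Stokes metric under a rough surface}

\subsection{Results of this section}
This section is deterministic. We first note that $g_L^h(p,p)$ is continuous in the positive profile $h\in\Y$. Indeed, in the coordinates $(x,z/h(x))$, the dissipation, the functional $\int up'$ and the divergence operator depend on $h\in C^1$ continuously in norm. By (A3), the divergence maps the fields satisfying the wall conditions onto $L^2$. Hence the projection onto its kernel is continuous in $h$ as well.

\begin{proposition}\label{p:cometric}
Let $p$ be a cosine polynomial.
\begin{enumerate}[(i)]
\item For positive $h\in\Y$, with a constant independent of $p$,
\[
g_L^h(p,p)^{1/2}\lesssim\|h\|_\infty^{5/2}\min\bigl\{\|(1+|s|)p'\|+\eps\|p''\|,\ (1+\|s\|_\infty)\|p'\|\bigr\}.
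\]
\item If $h_L\in\Y$ converge uniformly to $h>0$ as $L\to\infty$ and $\|\eps h_L'\|$ is bounded, then
\[
\limsup_{L\to\infty}g_L^{h_L}(p,p)\le\int m(h)(p')^2.
\]
\end{enumerate}
\end{proposition}

\begin{proposition}\label{p:flows}
Let $h\in\Y\cap\U_\delta$.
\begin{enumerate}[(i)]
\item For $r\in H^2(O)\cap H_0^1(O)$ we have $|r'|_{L,h}+|(rh)'|_{L,h}\le C_\delta(\|r\|+\eps^2\|r''\|)$.
\item Let $j$ be a sine polynomial, let $a\in C^\infty(\overline O)$ satisfy $0<a\le h$, and put
\begin{equation}\label{e:U}
U=\frac{j}{m(a)}\Bigl(ba+\frac{a^2}2\Bigr).
\end{equation}
Then $|(j+U(h-a))'|_{L,h}^2\le\int j^2/m(a)+C_{j,a,\delta}\,\eps^2$.
\item The functions $\cos(\pi k\cdot)$ and $X_{\sin(\pi k\cdot)}(h)$, $k\ge1$, span a dense subspace of $\mathcal T_h$.
\end{enumerate}
\end{proposition}

\subsection{Bounds on the dual metric}
\begin{proof}[Proof of Proposition \ref{p:cometric}]
Let $f=p'$, which vanishes at $0$ and $1$, and let $D_L(u,v)\le1$. Integration in $z$ gives
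\[
\int_{\Omega_h}uf=\int_Ofh\,u(\cdot,0)+\int_{\Omega_h}f(h-z)(\partial_zu+\eps^2\partial_xv)-I\bigl(f(h-z)\bigr),\qquad I(\varphi)=\eps^2\int_{\Omega_h}\varphi\,\partial_xv.
\]
By the Cauchy--Schwarz inequality, the first two terms together are at most $(\int m(h)f^2)^{1/2}$. Since $v$ vanishes on the substrate, $\|\eps v\|_{L^2(\Omega_h)}\le\|h\|_\infty$. For Lipschitz $\varphi$ vanishing on the free surface and on the side walls, it follows that
\begin{equation}\label{e:I}
|I(\varphi)|\le\|h\|_\infty\|\eps\partial_x\varphi\|_{L^2(\Omega_h)}.
\end{equation}
The choice $\varphi=f(h-z)$ proves the first bound in (i), as $\|h\|_\infty\ge1$.

In the variables $(x/\eps,z)$, the bulk integrand of $D_L$ is twice the squared symmetric gradient of $(u,\eps v)$. Extend $h$ and $v$ evenly and $u$ oddly across the side walls, and let $\Lambda=1+\|s\|_\infty$. Every point of the liquid is joined to the substrate by a segment of direction $\mathbf t=(\Lambda^{-1},1)$ which stays in the liquid. The derivative of $(u,\eps v)\cdot\mathbf t$ along $\mathbf t$ involves only the symmetric gradient. Integration along the segments gives $\|\Lambda^{-1}u+\eps v\|_{L^2(\Omega_h)}\lesssim\|h\|_\infty$. Hence $\|u\|_{L^2(\Omega_h)}\lesssim\Lambda\|h\|_\infty$, which proves the second bound in (i).

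For (ii), take admissible $(u_L,v_L)$ on $\Omega_{h_L}$ with $D_L\le1$. We have to show that $I(f(h_L-z))\to0$. For small $\eta>0$ write
\[
f(h_L-z)=f\min\{h_L-z,\eta\}+f(h_L-z-\eta)_+=\varphi_1+\varphi_2.
\]
By \eqref{e:I}, $|I(\varphi_1)|\le C(\eta^{1/2}+\eps)$. Partition $O$ into intervals $B$ with lengths in $[\eps,2\eps]$. For large $L$, the rectangles $B\times(0,\inf_Bh_L)$ cover $\Omega'=\{0<z<h-\eta/2\}$. In the variables $(x/\eps,z)$ their sides are bounded above and below. Korn's inequality (A3) on each of them shows that $\eps^2\partial_xv_L$ is bounded in $L^2(\Omega')$. It converges weakly to zero, since $\eps^2v_L\to0$ in $L^2$. For large $L$, the function $\varphi_2$ vanishes outside $\Omega'$, and it converges uniformly. Thus $I(\varphi_2)\to0$, and we conclude by letting $\eta\to0$.
\end{proof}

\subsection{Test flows}
\begin{proof}[Proof of Proposition \ref{p:flows}]
A stream function $\psi\in H^2(\Omega_h)$ which vanishes on the substrate and the side walls gives the field $(\partial_z\psi,-\partial_x\psi)$. This field is admissible, provided that also $\partial_z\psi(\cdot,0)=0$ in case $b=0$. It induces $\dot h=-\partial_x[\psi(x,h(x))]$.

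For (i), let $\kappa$ be smooth, zero near $0$ and one on $[\delta,\infty)$. Take $\psi=r(x)\kappa(z)$ and $\psi=r(x)z\kappa(z)$, and use $\|r'\|^2\le\|r\|\|r''\|$.

For (ii), take
\[
\psi=Uz+\frac{j}{6m(a)}\bigl((a-z)_+^3-a^3\bigr).
\]
This is the parabolic profile below $a$, continued as a plug flow above $a$. The function $\psi$ is $C^2$ and does not depend on $h$ or $L$, and $\psi(x,h)=j+U(h-a)$. Moreover, $\partial_zu=j(a-z)_+/m(a)$ and $u(\cdot,0)=jba/m(a)$. These two contribute exactly $\int j^2/m(a)$ to $D_L$. All other terms are $O(\eps^2)$.

For (iii), let $\mathcal S$ be the closed span. By (i), it contains all mean-free functions in $H^1(O)$. By \eqref{e:XU}, it then contains $(Uh)'$ for every sine polynomial $U$, and by (i) also for every $U\in C_c^\infty(O)$. Now approximate a given admissible field in $H^1$ by fields which are smooth in $(x,z/h(x))$, each component vanishing near the walls on which it is required to vanish. After adding a small multiple of $(0,z/h)$, the divergence has mean zero. It is small in $L^2$, so by (A3) we can remove it with a small correction in $H_0^1(\Omega_h)^2$. The resulting admissible fields have traces $(U,v_0)\in C_c^\infty(O)\times C^\infty(\overline O)$ on the free surface. Their surface velocities $v_0-Uh'=(v_0+U'h)-(Uh)'$ belong to $\mathcal S$.
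\end{proof}

\section{Existence and uniform tightness of the fluctuating Stokes flow}

\subsection{Result of this section}
We construct $h^L$ and prove the following estimate. Together, these give Theorem~\ref{thm:ex}.

\begin{proposition}\label{p:tight}
Let $h^L$ start from $\mu_L^+$. For $q<\infty$, $\eta>0$ and $|t-t'|\le1$,
\[
\|h^L_t(x)-h^L_{t'}(y)\|_{L^q}\le C\bigl(|t-t'|^{1/8-\eta}+|x-y|^{1/2}\bigr),
\]
where $C$ stays bounded as $L\to\infty$. In particular, the paths lie in $C^{1/8-,1/2-}_{t,x}$, and their laws are tight on this space along every sequence $L\to\infty$.
\end{proposition}

\subsection{Closability and the associated diffusion}
Fix $L$, and let $F_k\in\D_0$ be an $\EE_L$-Cauchy sequence with $F_k\to0$ in $L^2(\mu_L^+)$. Along a subsequence, $\sum_k\EE_L(F_{k+1}-F_k)^{1/2}<\infty$. For almost every $h$, the differentials $\diff F_k$ then converge in $\mathcal T_h^*$ to some $\omega(h)$. By Fatou's lemma, they also converge in mean square.

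Let $X$ be one of the fields in Proposition~\ref{p:flows}\,(iii). By part (i) of that proposition and \eqref{e:YU}, $|X|_{L,h}$ is square integrable on each $\U_\delta$. For $G\in\TT$, Proposition~\ref{p:div} gives
\[
\int G\,\omega.X\dd\mu_L=\lim_k\int G\,\partial_XF_k\dd\mu_L=-\lim_k\int F_k(G\Div X+\partial_XG)\dd\mu_L=0.
\]
So almost every $\omega(h)$ vanishes on these countably many vectors. As their span is dense, $\omega=0$. Hence $\EE_L(F_k)\to0$, and the form is closable.

The algebra $\D_0$ is dense in $C(\mathcal P)$ by the Stone--Weierstrass theorem, and $\mu_L^+$ has full support in $\mathcal P$. By the chain rule, $\EE_L$ is Markovian and local on $\D_0$, and $\EE_L(1)=0$. Now (A5) provides the diffusion $h^L$.

\subsection{Uniform regularity}
\begin{proof}[Proof of Proposition \ref{p:tight}]
We argue as in \cite[Section 4]{GOS}. The moment bounds of Proposition~\ref{p:static} pass to $\mu_L^+$, because $\mu_L(\U)$ is positive and has a positive limit. Spatial increments are covered by \eqref{e:linear}.

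Write $\Pi_Kh(x)=\int ph$, where $\|p'\|\lesssim K^{3/2}$ and $\|p''\|\lesssim K^{5/2}$. We use the first bound of Proposition~\ref{p:cometric}\,(i) if $K\le1/\eps$, and the second one otherwise. In the latter case $L\lesssim K^2$, so by \eqref{e:slope} every $L^q$-norm of $\|s\|_\infty$ is $O(K^\eta)$. In both cases $\|g_L^h(p,p)^{1/2}\|_{L^q}\le CK^{3/2+\eta}$. With \eqref{e:tail} and \eqref{e:LZ} we obtain
\[
\|h^L_t(x)-h^L_{t'}(x)\|_{L^q}\le C\bigl(K^{-1/2}+K^{3/2+\eta}|t-t'|^{1/2}\bigr).
\]
Take $K=\lceil|t-t'|^{-1/4}\rceil$ and apply Kolmogorov's criterion. The H\"older continuous version is indistinguishable from $h^L$, since both are continuous in $\mathcal P$.
\end{proof}

\section{Weak equals strong for the lubrication mobility}\label{s:HW}

\subsection{Result of this section}
Let $F$ be bounded and measurable on $\U$. We call a measurable map $J\colon\U\to L^2(O)$ a \emph{weak gradient} of $F$ if $\Gamma=\int_Om(h)J^2$ belongs to $L^1(\mu^+)$ and
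\begin{equation}\label{e:weak}
\int G\,\Bigl(\int_OJj\Bigr)\dd\mu=\int F\,(G\ell_e-\partial_eG)\dd\mu,\qquad e=-j',\quad \ell_e(h)=-\int_Ohe'',
\end{equation}
for all $G\in\TT$ and all sine polynomials $j$. For $F\in\D_0$, the weak gradient is $\nabla F:=\partial_x\diff F$.

\begin{proposition}\label{p:HW}
If a bounded function $F$ has a weak gradient, then $F\in\D(\EE)$ and $\EE(F)\le\int\Gamma\dd\mu^+$.
\end{proposition}

The idea is to contract finitely many modes towards the flat film. This moves profiles away from the degeneracy, to a region where Gaussian calculus applies. The resulting commutator is small because a Brownian path spends little time near its minimum.

\subsection{Approximation by contraction of the low modes}
\begin{proof}[Proof of Proposition \ref{p:HW}]
We may assume $|F|\le1$.

\emph{Step 1. (The flat space)} Let $\W$ be the set of bounded functions $H$ on $\MM$ which satisfy \eqref{e:weak} for all $G\in\D_0$, with some $\nabla H\in L^2(\mu;L^2(O))$ in place of $J$. Every $H\in\W$ is a limit of uniformly bounded functions in $\D_0$, with convergence of the functions and their gradients in $L^2(\mu)$. Indeed, $\E_\mu[H\,|\,\Pi_lh]$ has the gradient $\E_\mu[\Ps_l\nabla H\,|\,\Pi_lh]$. Both converge as $l\to\infty$, and in finite dimensions one can mollify. In particular, $\W$ is an algebra and the product rule holds.

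\emph{Step 2. (A compactly supported cutoff)} Put $P_k=\Pi_{2^k}$ and
\[
\chi_N(h)=\theta\bigl(2^{-N}\|P_Nh\|_\X\bigr)\prod_{k\ge N}\theta\bigl(2^{k/8}\|(P_{k+1}-P_k)h\|_\X\bigr).
\]
The factor with index $k$ lies in $\D_0$, and its gradient is bounded by $2^{Ck}$. By \eqref{e:tail}, its argument exceeds one with probability $O(2^{-qk})$ for every $q$. The same is true of the first factor, with $k=N$. So the partial products converge in every $L^q(\mu)$, together with their gradients. It follows that $\chi_N\in\W\cap\D(\EE)$, and that $\chi_N\to1$ in $L^2$ and $\EE(\chi_N)\to0$ as $N\to\infty$.

Let $\KK$ be the set on which all the arguments of $\theta$ are at most two. It is compact in $\MM$, both $\chi_N$ and $\nabla\chi_N$ vanish outside it, and
\begin{equation}\label{e:K}
\|h-P_kh\|_\infty\le C_02^{-k/8}\qquad\text{for }h\in\KK,\ k\ge N.
\end{equation}
We fix $N$ with $C_02^{-N/8}\le\frac12$, write $\chi=\chi_N$, and let constants depend on $N$. Since $m(h)$ is bounded on $\KK$, Step 1 gives
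\begin{equation}\label{e:chiH}
\chi H\in\D(\EE),\qquad \EE(\chi H)=\int\!\!\int_Om(h)|\nabla(\chi H)|^2\dd x\dd\mu^+\qquad\text{for all }H\in\W.
\end{equation}

\emph{Step 3. (The contraction)} Let $\lambda\in(0,\frac12)$, and let $k\ge N$ be minimal with $C_02^{-k/8}\le\lambda/8$. Then $2^k\lesssim\lambda^{-8}$. Choose $\zeta\in\D_0$ with $\zeta=1$ where $\min P_kh>\lambda/3$, and $\zeta=0$ where $\min P_kh<\lambda/4$. By \eqref{e:K}, $\zeta\chi$ is supported in a compact subset of $\U$. Let $G_0\in\TT$ equal one near this set. We test \eqref{e:weak} with $G_0\zeta\chi^{(l)}G$, where $G\in\D_0$ and $\chi^{(l)}$ are the partial products of $\chi$. Only finitely many factors vary in the direction $e$, so we can let $l\to\infty$ by dominated convergence. This shows that $H=\zeta\chi F$, extended by zero, belongs to $\W$, with $\nabla H=\zeta\chi J+F\nabla(\zeta\chi)$.

Define $Th=h+\lambda(1-P_Nh)$. This map multiplies the first $2^N$ nonconstant modes by $1-\lambda$, so
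\begin{equation}\label{e:push}
T_\#\mu\le(1-\lambda)^{-2^N}\mu.
\end{equation}
By Step 1, $H\circ T\in\W$, with gradient $(1-\lambda\Ps_{2^N})(\nabla H)\circ T$. For $h\in\U\cap\KK$ we have
\begin{equation}\label{e:lift}
Th\ge(1-\lambda)h+\tfrac\lambda2\ge\tfrac12(h+\lambda),\qquad \min P_kTh\ge\tfrac38\lambda.
\end{equation}
Hence $Th\in\U$, and $\zeta=1$ near $Th$. At the point $Th$ we therefore have $H=\chi F$ and $\nabla H=J_1:=\chi J+F\nabla\chi$. Put $\Gamma_1=\int_Om(h)J_1^2$ and
\[
\Psi(h)=\lambda^2\int_O\bigl(\lambda^2+(P_kh)^2\bigr)^{-3/2}.
\]
On $\U\cap\KK$, the function $\Psi$ is comparable to $\lambda^2\int(h+\lambda)^{-3}$. By \eqref{e:lift}, $m(h)\le(1-\lambda)^{-3}m(Th)$ and $\lambda^2\int1/m(Th)\lesssim\Psi(h)$. Moreover,
\[
\|\Ps_{2^N}J_1(Th)\|^2\lesssim\|J_1(Th)\|_1^2\le\Gamma_1(Th)\int_O\frac1{m(Th)}.
\]
Altogether, almost everywhere on $\U\cap\KK$,
\begin{equation}\label{e:comm}
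\Bigl(\int_Om(h)|\nabla(H\circ T)|^2\Bigr)^{1/2}\le\bigl((1-\lambda)^{-3/2}+C\Psi(h)^{1/2}\bigr)\,\Gamma_1(Th)^{1/2}.
\end{equation}

\emph{Step 4. (The commutator)} On $\U\cap\KK$ we have
\[
\Psi(h)\lesssim\lambda^{1/4}\int_O(h-\min h)^{-5/4}.
\]
This integral has all moments under $\mu$. Indeed, the local time of $h$ vanishes at the level $\min h$. By (A4), its value at $\min h+y$ is at most $My^{1/3}$, where $M$ has all moments. The integral is thus at most $1+M\int_0^1y^{-11/12}\dd y$. Consequently,
\[
\mu^+\bigl(\KK\cap\{\Psi>\lambda^{1/8}\}\bigr)=O(\lambda^q)\qquad\text{for every }q.
\]
The function $\vartheta=\theta(\lambda^{-1/8}\Psi)$ lies in $\D_0$, and its gradient is bounded by a fixed power of $1/\lambda$. As $\lambda\to0$, we get $\chi\vartheta\to\chi$ in $L^2(\mu^+)$ and $\EE(\chi\vartheta)\to\EE(\chi)$.

\emph{Step 5. (Conclusion)} By \eqref{e:chiH}, $F_\lambda=\chi\vartheta\,(H\circ T)$ belongs to $\D(\EE)$. On $\U$ it equals $\chi\vartheta\,((\chi F)\circ T)$. By \eqref{e:push} and the density of continuous functions, composition with $T$ tends to the identity strongly on $L^2(\mu)$. Hence $F_\lambda\to\chi^2F$ in $L^2(\mu^+)$. Since $\Psi\le2\lambda^{1/8}$ where $\vartheta\ne0$, the bounds \eqref{e:comm} and \eqref{e:push} give
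\[
\limsup_{\lambda\to0}\EE(F_\lambda)^{1/2}\le\EE(\chi)^{1/2}+\Bigl(\int\Gamma_1\dd\mu^+\Bigr)^{1/2}\le2\,\EE(\chi_N)^{1/2}+\Bigl(\int\Gamma\dd\mu^+\Bigr)^{1/2}.
\]
A closed form, extended by $+\infty$, is lower semicontinuous on $L^2$. We use this first as $\lambda\to0$ and then as $N\to\infty$.
\end{proof}

\section{The lower bound}

\subsection{Result of this section}
Throughout this section, $L\to\infty$ along a sequence. We are given $F_L\in\D_0$ with $|F_L|\le1$ and $\sup_L\EE_L(F_L)<\infty$, and a bounded function $F$, such that
\begin{equation}\label{e:wconv}
\int F_LG\dd\mu_L^+\to\int FG\dd\mu^+\qquad\text{for all }G\in C_b(\MM).
\end{equation}

\begin{proposition}\label{p:liminf}
The function $F$ has a weak gradient, and $\int\Gamma\dd\mu^+\le\liminf_L\EE_L(F_L)$.
\end{proposition}

We first show that $F_L$ hardly depends on the high modes. We then identify the limits of its derivatives in smooth directions and along the transport fields. Finally, we combine the two into the flows of Proposition~\ref{p:flows}\,(ii).

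\subsection{Dependence on the high modes}
\begin{lemma}\label{l:poincare}
There is $R_0$ such that, for all $\delta\in(0,1)$, $R\ge R_0$ and $K\ge1$, some function $\bar F_L$ of $\Pi_Kh$ satisfies $|\bar F_L|\le1$ and
\[
\|(F_L-\bar F_L)\mathbf 1_{\U_\delta}\|_{L^2(\mu_L)}\le C_{\delta,R}\bigl(K^{-7/4}+\eps^{8/5}\bigr)+C\eps/R.
\]
The constants do not depend on $K$ and $L$, and $C$ does not depend on $R$.
\end{lemma}

\begin{proof}
The set $\mathcal C=\{h\in\Y\cap\U_\delta:\int(1+s^2)^3<R\}$ is open and convex. For large $R_0$, \eqref{e:slope}, \eqref{e:LLN} and Chebyshev's inequality give $\mu_L(\U_\delta\setminus\mathcal C)\lesssim\eps^2/R^2$.

Let $h\in\mathcal C$, and let $Y$ be a cosine polynomial with $\Pi_KY=0$. Since $\int V''(s)^{-2}\le R/\gamma^2$, H\"older's inequality gives
\[
\|Y'\|_{4/3}+\eps^2\|Y''\|\le C_R\,Q_h(Y)^{1/2}.
\]
Put $r=\int_0^\cdot Y$. By the inequalities of Hausdorff--Young and Gagliardo--Nirenberg,
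\[
\|r\|\lesssim\Bigl(\sum_{k>K}k^{-8}\Bigr)^{1/4}\|Y'\|_{4/3}\lesssim K^{-7/4}\|Y'\|_{4/3},\qquad \|r''\|=\|Y'\|\lesssim\|Y'\|_{4/3}^{4/5}\|Y''\|^{1/5}.
\]
Proposition~\ref{p:flows}\,(i) now yields $|Y|_{L,h}\le\kappa\,Q_h(Y)^{1/2}$ with $\kappa=C_{\delta,R}(K^{-7/4}+\eps^{8/5})$. As $(\partial_YF_L)^2\le\Gamma_L(F_L)|Y|_{L,h}^2$, Lemma~\ref{l:BL} applies with $A=\kappa^2\Gamma_L(F_L)$. We set $\bar F_L=0$ where the conditional expectation is undefined. On $\U_\delta\setminus\mathcal C$ we use $|F_L-\bar F_L|\le2$.
\end{proof}

\subsection{Smooth directions}
\begin{lemma}\label{l:smooth}
For every mean-free cosine polynomial $e$ there is a function $\partial_eF$ on $\U$, linear in $e$ and square integrable on each $\U_\delta$, such that for all $G\in\TT$
\[
\lim_L\int G\,\partial_eF_L\dd\mu_L=\int F(G\ell_e-\partial_eG)\dd\mu=\int G\,\partial_eF\dd\mu.
\]
\end{lemma}

\begin{proof}
The function $\Delta_L=\Div e+\ell_e$ is bounded in $L^2(\mu_L)$, and
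\[
\int G\,\partial_eF_L\dd\mu_L=\int F_L(G\ell_e-\partial_eG)\dd\mu_L-\int F_LG\Delta_L\dd\mu_L.
\]
The first term on the right converges by \eqref{e:wconv}. For the second, fix $K$ with $\Pi_Ke=e$. By Lemma~\ref{l:poincare} and \eqref{e:tail}, replacing $F_LG$ by $\bar F_L\,G(\Pi_Kh)$ causes an error of at most $CK^{-1/4}+o(1)$. We may then replace $\Delta_L$ by
\[
\E_{\mu_L}[\Delta_L\,|\,\Pi_Kh]=\ell_e-\partial_e\Phi_L,
\]
where $e^{-\Phi_L}$ is the density of $\Pi_Kh$. This density is positive, differentiable and log-concave. The laws of $\Pi_Kh$ converge to a Gaussian law with density $e^{-\Phi}$, where $\partial_e\Phi=\ell_e$. By (A2), $\ell_e-\partial_e\Phi_L\to0$ locally uniformly, and hence in probability. Being bounded in $L^2(\mu_L)$, this function tends to zero in $L^1(\mu_L)$. Letting $K\to\infty$ proves the first equality.

By Proposition~\ref{p:flows}\,(i), $\partial_eF_L$ is bounded in $L^2(\U_\delta,\mu_L)$. The limit is therefore at most $C_{\delta,e}\|G\|_{L^2(\mu)}$ if $G$ vanishes outside $\U_\delta$. Such $G$ are dense in $L^2(\U_\delta,\mu)$, so the Riesz representation theorem provides $\partial_eF$.
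\end{proof}

\subsection{Transport of the roughness}
From now on we take $K=\lceil\eps^{-2/3}\rceil$. For $G\in\TT$ we put
\[
G_L(h)=G(\Pi_Kh)\,\theta\bigl(K^{1/8}\|\Pi_K^\perp h\|_\X\bigr).
\]
The support of $G_L$ lies within distance $2K^{-1/8}$ of that of $G$. For large $L$ it is therefore contained in a fixed $\U_\delta$. By \eqref{e:tail}, $\|G_L-G\|_{L^2(\mu_L)}\to0$.

\begin{lemma}\label{l:transport}
Let $U$ be as in \eqref{e:XU} and $Z_L=\Pi_K^\perp X_U$. Then $\int G_L\,\partial_{Z_L}F_L\dd\mu_L\to0$.
\end{lemma}

\begin{proof}
Put $\Xi_L=G_L\Div Z_L+\partial_{Z_L}G_L$, so that
\begin{equation}\label{e:Xi}
\int G_L\,\partial_{Z_L}H\dd\mu_L=-\int H\,\Xi_L\dd\mu_L\qquad\text{for all }H\in C^1_b(\MM).
\end{equation}
By Proposition~\ref{p:div}, $\|\Div Z_L\|_{L^2}\lesssim\eps^{-1}+K^{3/2}\lesssim\eps^{-1}$. Since $\Pi_KZ_L=0$, the derivative in $\partial_{Z_L}G_L$ falls only on the second factor of $G_L$. Thus
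\[
|\partial_{Z_L}G_L|\lesssim K^{1/8}\|Z_L\|_\X\,\mathbf 1\{\|\Pi_K^\perp h\|_\X\ge K^{-1/8}\}.
\]
By \eqref{e:slope}, the moments of $\|Z_L\|_\X$ grow at most polynomially in $L$. By \eqref{e:tail}, the probability of the event decays faster than any power. Hence $\|\Xi_L\|_{L^2}\lesssim\eps^{-1}$.

If $H$ depends only on $\Pi_Kh$, the left-hand side of \eqref{e:Xi} vanishes. So $\Xi_L$ has conditional mean zero given $\Pi_Kh$. It also vanishes outside $\U_\delta$. Lemma~\ref{l:poincare} now gives
\[
\Bigl|\int F_L\,\Xi_L\dd\mu_L\Bigr|=\Bigl|\int(F_L-\bar F_L)\,\Xi_L\dd\mu_L\Bigr|\le C_{\delta,R}\bigl(\eps^{1/6}+\eps^{3/5}\bigr)+\frac CR.
\]
We let $L\to\infty$ and then $R\to\infty$.
\end{proof}

\subsection{Recovering the mobility}
\begin{proof}[Proof of Proposition \ref{p:liminf}]
\emph{Step 1. (The corrected direction)} Fix a sine polynomial $j$, a smooth function $a>0$ on $\overline O$ and $\delta>0$. Let $e=-j'$, let $U$ be given by \eqref{e:U}, and put $\mathcal O=\{h\in\U_\delta:h>a\}$. By \eqref{e:XU},
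\[
e-Z_L=-\bigl(j+U(h-a)\bigr)'+r',\qquad r=\Ps_K(Uh)-Ua-\int_0^\cdot\Pi_K^\perp Y_U.
\]
Here $r\in H^2\cap H_0^1$. By \eqref{e:YU} and the compactness of the embedding $\X\subset L^2(O)$,
\[
\|r-U(h-a)\|\le o(1)\|h\|_\X,\qquad \eps^2\|r''\|\lesssim\eps^2K^2\|h\|_\infty+\eps\|s\|,
\]
where $o(1)$ does not depend on $h$. Note that $\eps^2K^2\to0$. For $h\in\Y\cap\mathcal O$, Proposition~\ref{p:flows} yields
\[
|e-Z_L|_{L,h}\le\mathfrak q(h)^{1/2}+o(1)\bigl(\|h\|_\X+\|s\|\bigr),\qquad \mathfrak q(h)^{1/2}:=\Bigl(\int\frac{j^2}{m(a)}\Bigr)^{1/2}+C_\delta\|U(h-a)\|.
\]
The constant $C_\delta$ does not depend on $a$.

Let $0\le G\in\TT$ be supported at positive distance from the complement of $\mathcal O$. We integrate the pointwise inequality
\[
\Gamma_L(F_L)\ge2\partial_eF_L-2\partial_{Z_L}F_L-|e-Z_L|_{L,h}^2
\]
against $G_L\dd\mu_L^+$. In the first term on the right we may replace $G_L$ by $G$, since $\partial_eF_L$ is bounded in $L^2(\U_\delta,\mu_L)$. Lemmas~\ref{l:smooth} and \ref{l:transport} and Proposition~\ref{p:static} then give
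\begin{equation}\label{e:local}
\liminf_L\int G_L\,\Gamma_L(F_L)\dd\mu_L^+\ge\int G\,(2\partial_eF-\mathfrak q)\dd\mu^+.
\end{equation}

\emph{Step 2. (Optimization)} Enumerate the triples $(j,a,\delta)$ in which $j$ is a sine polynomial and $a$ a positive polynomial, both with rational coefficients, and $\delta\in(0,1)$ is rational. Let $\mathcal O_i$ be the set, and $\omega_i$ the function $2\partial_eF-\mathfrak q$, belonging to the $i$-th triple.

Consider finitely many disjoint compact sets $A_i\subset\mathcal O_i$. Choose cutoffs $G^i\in\TT$ for them, with values in $[0,1]$ and supported in small disjoint neighborhoods. Then $\sum_iG_L^i\le1$. Summing \eqref{e:local} and shrinking the neighborhoods, we find
\[
\liminf_L\EE_L(F_L)\ge\sum_i\int_{A_i}\omega_i\dd\mu^+.
\]
By inner regularity, this holds for disjoint Borel sets $A_i\subset\mathcal O_i$. Monotone convergence then gives
\[
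\liminf_L\EE_L(F_L)\ge\int\sup_i\bigl(\omega_i^+\mathbf 1_{\mathcal O_i}\bigr)\dd\mu^+.
\]
Fix $h\in\U_\delta$ and $j$, and let $a\to h$ uniformly from below. Then $U$ stays bounded, so $\mathfrak q(h)\to\int j^2/m(h)$. The last integrand is therefore at least
\[
\Gamma(h):=\sup_j\Bigl\{2\,\partial_{-j'}F(h)-\int_O\frac{j^2}{m(h)}\Bigr\}.
\]
In particular, $\Gamma$ is finite almost everywhere. For such $h$, the linear functional $j\mapsto\partial_{-j'}F(h)$ is represented by some $J(h)\in L^2(O)$ with $\int m(h)J^2=\Gamma(h)$. The map $J$ is measurable because its sine coefficients are. By Lemma~\ref{l:smooth}, it satisfies \eqref{e:weak}.
\end{proof}

\section{Convergence to the stochastic thin-film diffusion}
We now prove Theorem~\ref{thm:lim}. The convergence of the measures is part of Proposition~\ref{p:static}.

\subsection{Mosco convergence}
For the upper bound, let $F\in\D_0$. Its differential depends continuously on $h$ and takes values in a bounded, finite-dimensional set of cosine polynomials. By Propositions~\ref{p:cometric}\,(i) and \ref{p:static}, $\Gamma_L(F)$ is bounded in $L^2(\mu_L^+)$. The laws of $(h,\|s\|)$ are tight. Every subsequence thus has a further subsequence along which Skorokhod's representation makes these pairs converge almost surely. The limiting profile has law $\mu^+$ and is positive. Proposition~\ref{p:cometric} and Fatou's lemma for uniformly integrable sequences give $\limsup_L\EE_L(F)\le\EE(F)$.

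For the lower bound, let $F_L\to F$ weakly. We may pass to a subsequence along which $\EE_L(F_L)$ tends to its lower limit $\mathfrak e$, and assume $\mathfrak e<\infty$. By density we may take $F_L\in\D_0$. For $M\in\mathbb N$, let $\tau_M$ be smooth, bounded and $1$-Lipschitz, with $\tau_M(y)=y$ for $|y|\le M$. Along a diagonal subsequence, $\tau_M(F_L)$ converges weakly to a bounded function $F^M$ for every $M$. Propositions~\ref{p:liminf} and \ref{p:HW}, applied to a multiple of $\tau_M(F_L)$, show that $\EE(F^M)\le\mathfrak e$.

Since $F_L$ is bounded in $L^2$, the $F^M$ are bounded in $L^2(\mu^+)$ and $\|F-F^M\|_{L^1(\mu^+)}\le C/M$. Hence $F^M\to F$ weakly in $L^2(\mu^+)$. Lower semicontinuity gives $\EE(F)\le\mathfrak e$, which proves (i).

\subsection{Convergence of the diffusions}
The law of $h^L$ started from $\rho_L\mu_L^+$ has the density $\rho_L(h_0)$ with respect to the stationary law. By uniform integrability and Proposition~\ref{p:tight}, these laws are tight on $C^{1/8-,1/2-}_{t,x}$. In the same way, the measures $\rho_L\mu_L^+$ are tight on $\MM$, so they converge there.

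Let $T^L_t$ and $T_t$ be the semigroups of $\EE_L$ and $\EE$. Fix $G_0,\dots,G_n\in\D_0$ and $t_1,\dots,t_n>0$. By (i), (A6) and induction, the uniformly bounded functions
\[
\Theta_L=G_0\,T^L_{t_1}\bigl(G_1\,T^L_{t_2}(\cdots T^L_{t_n}G_n)\bigr)
\]
converge strongly to the corresponding expression $\Theta$ for $T_t$. For each $\eta>0$ there is thus a continuous $G$, obeying the same uniform bound, with $\|\Theta-G\|_{L^2(\mu^+)}<\eta$ and $\limsup_L\|\Theta_L-G\|_{L^2(\mu_L^+)}<\eta$. We have $\int G\rho_L\dd\mu_L^+\to\int G\rho\dd\mu^+$. Letting $\eta\to0$ and using uniform integrability, we obtain
\[
\int\Theta_L\,\rho_L\dd\mu_L^+\to\int\Theta\,\rho\dd\mu^+.
\]
By the Markov property, every limit point has the finite-dimensional distributions of the stochastic thin-film diffusion started from $\rho\mu^+$. This proves (ii).\qed

\appendix
\section{Prerequisites}\label{app}

\begin{enumerate}[({A}1)]
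\item Let $e^{-\Phi}$ be a probability density on an open convex subset of $\R^n$, with $\Phi\in C^2$ and $D^2\Phi>0$. Then $\Var F\le\int DF\cdot(D^2\Phi)^{-1}DF\,e^{-\Phi}$ \cite[Theorem 4.1]{BL}. Linear images and weak limits of log-concave measures are log-concave. A log-concave real random variable $Z$ satisfies $\|Z\|_{L^q}\le C_q\|Z\|_{L^2}$ \cite{Bo}.

\item Suppose that log-concave densities $e^{-\Phi_n}$ on $\R^k$ converge weakly to a density $e^{-\Phi}$. Then they converge almost everywhere \cite[Proposition 2]{CS}. If $\Phi_n$ and $\Phi$ are finite and differentiable, it follows that $D\Phi_n\to D\Phi$ locally uniformly \cite[Theorems 10.8 and 25.7]{Ro}.

\item On a bounded Lipschitz domain, every mean-free $f\in L^2$ is the divergence of a field in $H_0^1$ of norm at most $C\|f\|_{L^2}$ \cite[Section III.3]{Ga}. Korn's inequality bounds the $H^1$-distance of a field from the rigid motions by the $L^2$-norm of its symmetric gradient. On a rectangle, if the normal component vanishes on one side, the full gradient is bounded in this way. The constant is uniform for side lengths in a compact subset of $(0,\infty)$.

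\item Brownian local time at time one is H\"older continuous of exponent $1/3$ in the space variable, and its H\"older seminorm has all moments \cite{BY}.

\item Consider a closable, Markovian and local form for a probability measure of full support on a compact metric space. Suppose that it vanishes on constants and is defined on a uniformly dense unital algebra of continuous functions which is stable under smooth composition. Its closure is a regular, local and conservative Dirichlet form, and has an associated diffusion \cite[Sections 3.1 and 7.2]{FOT}. The forward-backward martingale decomposition \cite{LZ}, \cite[Section 5.7]{FOT} and the Burkholder--Davis--Gundy inequality give, for the stationary process $h^L$, $F\in\D_0$ and $q\ge2$,
\begin{equation}\label{e:LZ}
\|F(h^L_t)-F(h^L_{t'})\|_{L^q}\le C_q|t-t'|^{1/2}\,\|\Gamma_L(F)^{1/2}\|_{L^q(\mu_L^+)}.
\end{equation}

\item A sequence $F_L\in L^2(\mu_L^+)$ converges \emph{weakly} to $F\in L^2(\mu^+)$ if its norms are bounded and \eqref{e:wconv} holds. Bounded sequences have weakly convergent subsequences. The sequence converges \emph{strongly} if, for each $\eta>0$, some $G\in C_b(\MM)$ satisfies $\|F-G\|_{L^2(\mu^+)}<\eta$ and $\limsup_L\|F_L-G\|_{L^2(\mu_L^+)}<\eta$. \emph{Mosco convergence} means that $\EE(F)\le\liminf_L\EE_L(F_L)$ whenever $F_L\to F$ weakly, and that each $F$ in a core of $\EE$ is the strong limit of a sequence with $\limsup_L\EE_L(F_L)\le\EE(F)$. It implies that $T^L_tF_L\to T_tF$ strongly whenever $F_L\to F$ strongly \cite[Theorem 2.4]{KS}.
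\end{enumerate}

\begin{thebibliography}{99}

\bibitem{AR} S.~Albeverio and M.~R\"ockner, \emph{Classical Dirichlet forms on topological vector spaces---closability and a Cameron--Martin formula}, J. Funct. Anal. 88 (1990), 395--436.

\bibitem{ASZ} L.~Ambrosio, G.~Savar\'e and L.~Zambotti, \emph{Existence and stability for Fokker--Planck equations with log-concave reference measure}, Probab. Theory Related Fields 145 (2009), 517--564.

\bibitem{BY} M.~T. Barlow and M.~Yor, \emph{Semi-martingale inequalities via the Garsia--Rodemich--Rumsey lemma, and applications to local times}, J. Funct. Anal. 49 (1982), 198--229.

\bibitem{Bo} C.~Borell, \emph{Convex measures on locally convex spaces}, Ark. Mat. 12 (1974), 239--252.

\bibitem{BL} H.~J. Brascamp and E.~H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. 22 (1976), 366--389.

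\bibitem{CFS} J.~Casado-D\'iaz, E.~Fern\'andez-Cara and J.~Simon, \emph{Why viscous fluids adhere to rugose walls: a mathematical explanation}, J. Differential Equations 189 (2003), 526--537.

\bibitem{CS} M.~Cule and R.~Samworth, \emph{Theoretical properties of the log-concave maximum likelihood estimator of a multidimensional density}, Electron. J. Stat. 4 (2010), 254--270.

\bibitem{DMS} B.~Davidovitch, E.~Moro and H.~A. Stone, \emph{Spreading of viscous fluid drops on a solid substrate assisted by thermal fluctuations}, Phys. Rev. Lett. 95 (2005), 244505.

\bibitem{DGKP} M.~A. Dur\'an-Olivencia, R.~S. Gvalani, S.~Kalliadasis and G.~A. Pavliotis, \emph{Instability, rupture and fluctuations in thin liquid films: theory and computations}, J. Stat. Phys. 174 (2019), 579--604.

\bibitem{FOT} M.~Fukushima, Y.~Oshima and M.~Takeda, \emph{Dirichlet forms and symmetric Markov processes}, 2nd ed., de Gruyter, 2011.

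\bibitem{Ga} G.~P. Galdi, \emph{An introduction to the mathematical theory of the Navier--Stokes equations}, 2nd ed., Springer, 2011.

\bibitem{GGKO} B.~Gess, R.~S. Gvalani, F.~Kunick and F.~Otto, \emph{Thermodynamically consistent and positivity-preserving discretization of the thin-film equation with thermal noise}, Math. Comp. 92 (2023), 1931--1976.

\bibitem{GOS} B.~Gess, F.~Otto and M.~Sauerbrey, \emph{Dirichlet form approach to stochastic thin-film equations}, arXiv:2610.42086 (2026).

\bibitem{GO} L.~Giacomelli and F.~Otto, \emph{Rigorous lubrication approximation}, Interfaces Free Bound. 5 (2003), 483--529.

\bibitem{NS} \emph{Global existence and the long-wave limit for Navier--Stokes films with order-one thickness variations}, preprint, arXiv:2612.28400 (2026).

\bibitem{GMR} G.~Gr\"un, K.~Mecke and M.~Rauscher, \emph{Thin-film flow influenced by thermal noise}, J. Stat. Phys. 122 (2006), 1261--1291.

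\bibitem{GOVW} N.~Grunewald, F.~Otto, C.~Villani and M.~G. Westdickenberg, \emph{A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit}, Ann. Inst. Henri Poincar\'e Probab. Stat. 45 (2009), 302--351.

\bibitem{GP} M.~G\"unther and G.~Prokert, \emph{A justification for the thin film approximation of Stokes flow with surface tension}, J. Differential Equations 245 (2008), 2802--2845.

\bibitem{GT} R.~S. Gvalani and M.~Tempelmayr, \emph{Stochastic estimates for the thin-film equation with thermal noise}, Comm. Math. Phys. 407 (2026), no.~189.

\bibitem{Ka} T.~Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem{KK} T.~Kay and S.~Kalliadasis, \emph{Microscopic derivation of stochastic thin-film equation and extensions to two-layer and evaporating films}, arXiv:2610.35422 (2026).

\bibitem{KM} H.~Kn\"upfer and N.~Masmoudi, \emph{Darcy's flow with prescribed contact angle: well-posedness and lubrication approximation}, Arch. Ration. Mech. Anal. 218 (2015), 589--646.

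\bibitem{KC} J.~Kuan and S.~\v{C}ani\'c, \emph{Well-posedness of solutions to stochastic fluid-structure interaction}, arXiv:2203.16109 (2022).

\bibitem{KS} K.~Kuwae and T.~Shioya, \emph{Convergence of spectral structures: a functional analytic theory and its applications to spectral geometry}, Comm. Anal. Geom. 11 (2003), 599--673.

\bibitem{LZ} T.~J. Lyons and W.~A. Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque 157--158 (1988), 249--271.

\bibitem{RY} D.~Revuz and M.~Yor, \emph{Continuous martingales and Brownian motion}, 3rd ed., Springer, 1999.

\bibitem{Ri} S.~Richardson, \emph{On the no-slip boundary condition}, J. Fluid Mech. 59 (1973), 707--719.

\bibitem{Ro} R.~T. Rockafellar, \emph{Convex analysis}, Princeton University Press, 1970.

\bibitem{Va} S.~R.~S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions II}, in: Asymptotic problems in probability theory, Pitman Res. Notes Math. Ser. 283, Longman, 1993, 75--128.

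\bibitem{Za} L.~Zambotti, \emph{Fluctuations for a conservative interface model on a wall}, ALEA 4 (2008), 167--184.

\end{thebibliography}
\end{document}
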